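\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\bL}{\mathbf L}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title{The uniform structure of $\ell_1$ and $L_1$:\\ graph norms and nonlinear liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that neither $\ell_1$ nor $L_1(0,1)$ is determined by its uniform structure. The space $\ell_1$ is uniformly homeomorphic to a complemented subspace of $L_1$ without the Radon--Nikod\'ym property, and to a subspace of $\ell_1$ that is not complemented in its bidual. The homeomorphisms and their inverses can be given the modulus $Kt\psi(t)$, where $\psi$ tends to infinity at zero as slowly as desired. The first example has no equivalent asymptotically uniformly convex norm, which answers a question of Godefroy, Lancien and Zizler.

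We also find renormings of $\ell_1$ that are uniformly homeomorphic to $\ell_1$ with one common modulus, while their Banach--Mazur distances to $\ell_1$ tend to infinity. It follows that a space which is complemented in its bidual and contains a complemented copy of $\ell_1$ is never determined by its uniform structure. The proofs use the norms $\max\{\eps\|x\|,\|Qx\|\}$ twice, first to build a projection and then to exclude one. The Lipschitz classification of $\ell_1$ and $L_1$ is not settled here.
\end{abstract}

\section{Introduction}

A Banach space is \emph{determined by its uniform structure} if every Banach space uniformly homeomorphic to it is linearly isomorphic to it. Which classical spaces are rigid in this sense? Ribe \cite{Rib84} found separable spaces that are not. Johnson, Lindenstrauss and Schechtman \cite{JLS96} proved rigidity for $\ell_p$ with $1<p<\infty$, by an argument that does not reach $p=1$.

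Kalton \cite{Kal12} later constructed non-isomorphic $\mathcal L_1$-spaces that are uniformly homeomorphic. The cases of $\ell_1$ and $L_1=L_1(0,1)$ themselves stayed undecided, and both are listed as open in \cite[Table 1]{GLZ14}. Non-isomorphic separable spaces that are even Lipschitz equivalent have recently been found \cite{OAI26,Tan26}. To our knowledge, those constructions decide neither case.

\begin{problem}\label{prob:main}
Is every Banach space uniformly homeomorphic to $\ell_1$ isomorphic to $\ell_1$? Does the corresponding statement hold for $L_1$?
\end{problem}

A related question concerns asymptotic uniform convexity (AUC), of which $\ell_1$ is the extreme example. The existence of an asymptotically uniformly \emph{smooth} norm is preserved by uniform homeomorphisms \cite{GKL01}. For convexity, partial results are due to Baudier, Kalton and Lancien \cite{BKL10} and to Kalton \cite{Kal13}. Problem 3 of \cite{GLZ14} asks whether a space that coarse Lipschitz embeds into an AUC space must have an equivalent AUC norm.

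We answer these three questions negatively. The starting point is classical \cite{AL78,Kal04}: if a surjective operator $q:Y\to E$ has a uniformly continuous right inverse, then $Y$ is uniformly homeomorphic to $\ker q\oplus E$. Usually $Y$ is designed to make such an inverse exist. Here $Y=\ell_1$ is prescribed, so we need a quotient of $\ell_1$ that lifts nonlinearly at every scale and does not lift linearly.

The renormings in Theorem B follow Azzouz's work on the upper semi-Fredholm radius \cite{Az26}. He tests a uniform estimate on the graph norms
\begin{equation}\label{eq:graph}
 |x|_{\eps,Q}=\max\{\eps\|x\|,\|Qx\|\},\qquad 0<\eps\le1.
\end{equation}
The estimate becomes an approximation of the identity with error $O(\eps)$ in these norms \cite[Proposition 5.3]{Az26}, and an approximation of this kind is corrected to a projection \cite[Lemma 3.1]{Az26}. Here a family of resolvents on $L_1$ satisfies an estimate of the same form, and the resulting projection supplies $E$. Afterwards the norms \eqref{eq:graph}, with $Q=q$, turn the absence of a linear lifting into a quantitative obstruction.

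We call two spaces \emph{almost Lipschitz equivalent} if they admit homeomorphisms with moduli arbitrarily close to linear; the definition is in Section~\ref{sec:prelim}. This relation is stronger than uniform homeomorphism.

\begin{theoremA}
There are a complemented subspace $E$ of $L_1$ and a closed subspace $H$ of $\ell_1$ such that $E$, $H$ and $\ell_1$ are almost Lipschitz equivalent and pairwise non-isomorphic. Moreover:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $E$ has the Schur property, fails the Radon--Nikod\'ym property, and has no equivalent AUC norm;
\item $H$ is not complemented in $H^{**}$.
\end{enumerate}
\end{theoremA}

This is Theorem~\ref{thm:A}. The word ``almost'' cannot be removed for $E$. A Lipschitz embedding of $E$ into $\ell_1$ would have a G\^ateaux derivative that is a linear embedding \cite[Chapters 6 and 7]{BL00}, and (i) excludes this. Rigidity also fails quantitatively inside the isomorphism class of $\ell_1$.

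\begin{theoremB}
There are a constant $K$ and spaces $Y_\eps$, $0<\eps\le1$, such that:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $Y_\eps$ is almost Lipschitz equivalent to $\ell_1$ with constant $K$;
\item every projection of $Y_\eps^{**}$ onto $Y_\eps$ has norm at least $1/(2\eps)$;
\item the Banach--Mazur distance satisfies $1/(2\eps)\le d(Y_\eps,\ell_1)\le21/\eps$.
\end{enumerate}
\end{theoremB}

Theorem~\ref{thm:B} proves this for explicit graph norms. Summing these spaces gives the second half of Problem~\ref{prob:main}.

\begin{theoremC}
Suppose that $X$ is complemented in $X^{**}$ and contains a complemented copy of $\ell_1$. Then $X$ is almost Lipschitz equivalent to a space that is not complemented in its bidual. In particular, $L_1$, every infinite-dimensional $L_1(\mu)$, and the trace class on $\ell_2$ are not determined by their uniform structure.
\end{theoremC}

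Several ingredients are borrowed. Norms of the form \eqref{eq:graph} occur already in \cite{JL80,Kal12}. Gluing maps across scales and correcting them by iteration follows \cite{Rib84,Kal04,Kal12}, and the linear obstruction is Lindenstrauss' lifting argument \cite{Lin64}. Our projection is a discrete form of the standard retraction onto a real interpolation space between a Banach space and the domain of a generator \cite[Section 1.14]{Tri78}. Convolutions by singular measures with vanishing Fourier coefficients are familiar non-representable operators \cite{DU77}. The truncation estimate of Lemma~\ref{lem:energy} is the one used for elliptic equations with measure data \cite{BG89}.

Subspaces of $L_1$ that fail the Radon--Nikod\'ym property, although their unit balls are precompact in measure, were discovered by Bourgain and Rosenthal \cite{BR80}; see also \cite{GKL96}. We need such a subspace to be complemented. Our $E$ is therefore also a counterexample to the conjecture that every infinite-dimensional complemented subspace of $L_1$ is isomorphic to $\ell_1$ or $L_1$. We have an unverified recollection of a recent announcement of a complemented subspace with the Schur property and without the Radon--Nikod\'ym property, and we claim no priority for this by-product. The construction below is proved in full.

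Section~\ref{sec:section} reduces the problem to approximate Lipschitz liftings. Section~\ref{sec:projection} constructs $E$, and Section~\ref{sec:geometry} establishes its two geometric properties. Section~\ref{sec:main} proves Theorems A, B and C. Section~\ref{sec:questions} lists what is left open.

\subsection{Notation and elementary facts}\label{sec:prelim}

All spaces are real. We write $X\cong X'$ for linear isomorphism and $\ell_1(X)$ for the $\ell_1$-sum of countably many copies of $X$. Finite direct sums carry the sum norm.

A \emph{gauge} is a nonincreasing function $\psi:(0,\infty)\to[1,\infty)$ such that $t\psi(t)$ is nondecreasing, and $\psi(t)\to\infty$, $t\psi(t)\to0$ as $t\downarrow0$. An example is $1+\log_+(1/t)$, and gauges may grow arbitrarily slowly at zero. We say that $X$ and $X'$ are \emph{almost Lipschitz equivalent with constant $K\ge1$}, written $X\approx X'$, if for every gauge $\psi$ there is a bijection $\Phi:X\to X'$ such that
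\[
 \|\Phi(x)-\Phi(x')\|\le K\,t\,\psi(t),\qquad t=\|x-x'\|>0,
\]
and $\Phi^{-1}$ satisfies the same inequality. Such a map is a uniform homeomorphism, and hence a coarse Lipschitz embedding.

Isomorphic spaces are almost Lipschitz equivalent, and $X\approx X'$ implies $X\oplus V\approx X'\oplus V$. The relation is transitive, and the constants multiply. Indeed, $\sqrt\psi$ is a gauge. If two maps with constants $K_1,K_2$ are chosen for it, and $u=K_1t\sqrt{\psi(t)}\ge t$, their composition has modulus at most $K_2u\sqrt{\psi(u)}\le K_1K_2\,t\psi(t)$.

A norm is AUC if, for every $t>0$,
\[
 \overline\delta(t)=\inf_{\|x\|=1}\ \sup_{\dim X/X_0<\infty}\ \inf_{z\in X_0,\ \|z\|\ge t}\|x+z\|-1>0,
\]
where $X_0$ ranges over closed subspaces. The usual norm of $\ell_1$ is AUC, and the property passes to subspaces.

We use the Kadec--Pe\l czy\'nski theorem: a non-reflexive closed subspace $V$ of $L_1$ contains a complemented copy of $\ell_1$, so that $V\cong V\oplus\ell_1$. We also use the Dunford--Pettis theorem: weakly convergent sequences in a $\sigma$-finite $L_1$ space are uniformly integrable and are uniformly small outside sets of finite measure. Both are in \cite[Chapter 5]{AK}. Finally, dual spaces and $L_1(\mu)$ spaces are $1$-complemented in their biduals. If $X$ is $\lambda$-complemented in its bidual, so is each $1$-complemented subspace of $X$.

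\section{The section formula and the reduction to approximate liftings}\label{sec:section}

A bounded operator $q:Y\to E$ has \emph{approximate liftings with constant $C\ge1$} if, for every $\delta>0$, there is a $C$-Lipschitz map $\sigma:E\to Y$ with
\begin{equation}\label{eq:approx}
 \sigma(0)=0,\qquad \|q\sigma(x)-x\|\le\delta\|x\|\quad(x\in E).
\end{equation}
The essential requirement is that $C$ does not depend on $\delta$. Applying the maps $\sigma$ coordinatewise shows that the property passes to $\ell_1$-sums of uniformly bounded operators with a common constant $C$.

\begin{lemma}\label{lem:glue}
If $q$ has approximate liftings with constant $C$, then for every $\eta>0$ there is a $5C$-Lipschitz map $f:E\to Y$ with $f(0)=0$ and $\|qf(x)-x\|\le\eta$ for all $x\in E$.
\end{lemma}
\begin{proof}
For $k\ge0$ choose $\sigma_k$ as in \eqref{eq:approx} with $\delta=\eta2^{-k-1}$. Put $f=\sigma_0$ on the unit ball. For $2^k\le\|x\|\le2^{k+1}$ put
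\[
 f(x)=(1-\theta)\sigma_k(x)+\theta\sigma_{k+1}(x),\qquad\theta=2^{-k}\|x\|-1.
\]
The definitions agree on the spheres, and the error is at most $\eta$ everywhere. For $x,x'$ in the same annulus,
\[
 \|f(x)-f(x')\|\le C\|x-x'\|+2^{-k}\|x-x'\|\cdot2C2^{k+1}=5C\|x-x'\|.
\]
Every segment is a finite union of segments, each lying in one closed annulus or in the unit ball. Hence the bound is global.
\end{proof}

\begin{proposition}\label{prop:section}
Suppose that $\|q\|\le M$ with $M\ge1$, and that $q$ has approximate liftings with constant $C$. Then $q$ is onto, and $Y\approx\ker q\oplus E$ with constant $12CM$.
\end{proposition}
\begin{proof}
Fix a gauge $\psi$, and put $L=5C$ and $\Lambda=1+LM$. For $k\ge1$ choose $0<t_k\le1$ with $\psi(t_k)\ge(2\Lambda)^k$, and define $\eta_{k-1}$ by $2\eta_{k-1}=2^{-k}t_k\psi(t_k)$. Then $\sum_k\eta_k<\infty$. Treating $t\le t_k$ and $t\ge t_k$ separately gives
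\begin{equation}\label{eq:min}
 \min\{\Lambda^kt,\,2\eta_{k-1}\}\le2^{-k}t\psi(t)\qquad(t>0).
\end{equation}
Let $f_k$ be given by Lemma~\ref{lem:glue} with error $\eta_k$. For $x\in E$ define
\[
 x_0=x,\qquad x_{k+1}=x_k-qf_k(x_k),\qquad s(x)=\sum_{k\ge0}f_k(x_k).
\]
For $k\ge1$ we have $\|x_k\|\le\eta_{k-1}$, so $\|f_k(x_k)\|\le L\eta_{k-1}$. The series converges, and $qs(x)=\sum_k(x_k-x_{k+1})=x$. The map $x\mapsto x_k$ is $\Lambda^k$-Lipschitz. With $t=\|x-x'\|$, inequality \eqref{eq:min} yields
\[
 \|s(x)-s(x')\|\le Lt+L\sum_{k\ge1}\min\{\Lambda^kt,2\eta_{k-1}\}\le10C\,t\psi(t).
\]
The map $\Phi(y)=(y-s(qy),qy)$ is a bijection of $Y$ onto $\ker q\oplus E$, with inverse $(h,x)\mapsto h+s(x)$. Since $\psi(Mt)\le\psi(t)$, their moduli are at most $(1+M+10CM)t\psi(t)$ and $(1+10C)t\psi(t)$, respectively.
\end{proof}

\section{Projections from graph norms}\label{sec:projection}

\subsection{The approximation estimate}

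For operators $Q,S$ on $X$, the norm of $I-S$ from $X$ into $(X,|\cdot|_{\eps,Q})$ is
\[
 \max\{\eps\|I-S\|,\ \|Q-QS\|\}.
\]
This is the quantity minimized in \cite[Proposition 5.3]{Az26}. The next proposition builds a projection from a commuting sequence in which this quantity is $O(\eps)$ for every pair of terms.

\begin{proposition}\label{prop:projection}
Let $(R_n)_{n\ge0}$ be commuting contractions on $X$ that converge strongly to $I$. Suppose that, for $m\ge n\ge0$ and $\eps=4^{n-m}$,
\begin{equation}\label{eq:hyp}
 \max\{\eps\|I-R_m\|,\ \|R_n-R_nR_m\|\}\le2\eps.
\end{equation}
Put $R_{-1}=0$, $D_n=R_n-R_{n-1}$ and $Jf=(2^nD_nf)_{n\ge0}$. Then
\[
 E=\{Jf:\ f\in X,\ Jf\in\ell_1(X)\}
\]
is the range of a projection $P$ on $\ell_1(X)$ with $\|P\|\le21$. Moreover $\|f\|\le\|Jf\|$ whenever $Jf\in E$, and $JR_0$ maps $X$ boundedly into $E$.
\end{proposition}
\begin{proof}
Put $V_n=R_n+R_{n-1}$, and define a bounded operator $U:\ell_1(X)\to X$ by
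\[
 Uy=\sum_{n\ge0}2^{-n}V_ny_n.
\]
For $m>n\ge0$, write $D_m=(I-R_{m-1})-(I-R_m)$. Then \eqref{eq:hyp} gives $\|D_mR_n\|\le10\cdot4^{n-m}$, and therefore $\|D_mV_n\|\le13\cdot4^{n-m}$. For $m\le n$ we use $\|D_mV_n\|\le4$. Thus, for every $n$,
\[
 \sum_{m\ge0}2^{m-n}\|D_mV_n\|\le4\sum_{m\le n}2^{m-n}+13\sum_{m>n}2^{n-m}\le21.
\]
It follows that $P=JU$ maps $\ell_1(X)$ into $E$ with norm at most $21$.

Commutativity gives $V_nD_n=R_n^2-R_{n-1}^2$. Hence, for $Jf\in E$,
\[
 UJf=\sum_nV_nD_nf=\lim_NR_N^2f=f.
\]
So $P$ is the identity on $E$. The identity $f=\sum_nD_nf$ gives $\|f\|\le\|Jf\|$. Finally $V_0=R_0$, so $JR_0f=P(f,0,0,\dots)$.
\end{proof}

\subsection{Resolvents on the cube}

Let $G=\{-1,1\}^{\mathbb N}$ carry its Haar probability $\mu$, and from now on realize $L_1$ as $L_1(G,\mu)$. Write $r_j$ for the coordinates and $w_\alpha=\prod_{j\in\alpha}r_j$ for the Walsh functions, where $\alpha\subset\mathbb N$ is finite. A \emph{polynomial} is a function of finitely many coordinates. Let $\cF_k=\sigma(r_1,\dots,r_k)$, and let $\EE_k$ be the corresponding conditional expectation.

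Partition $\mathbb N$ into consecutive intervals $I_1,I_2,\dots$ and set
\begin{equation}\label{eq:blocks}
 |I_n|=N_n=16^{n^2},\qquad a_j=n\quad(j\in I_n),\qquad a(\alpha)=\sum_{j\in\alpha}a_j.
\end{equation}
The rates $a_j$ are nondecreasing and tend to infinity very slowly. On polynomials define
\[
 Aw_\alpha=a(\alpha)w_\alpha,\qquad T_tw_\alpha=e^{-ta(\alpha)}w_\alpha,\qquad
 R_n=\int_0^\infty4^ne^{-4^nt}\,T_t\,dt.
\]
The operator $T_t$ is convolution with the product probability under which $r_j$ has mean $e^{-ta_j}$. Consequently $T_t$ and $R_n$ extend to commuting positive contractions on $L_1$ that preserve integrals. We have
\[
 R_nw_\alpha=\frac{4^n}{4^n+a(\alpha)}\,w_\alpha.
\]
Thus $R_n\to I$ strongly, and on polynomials
\begin{equation}\label{eq:resolvent}
 AR_n=4^n(I-R_n).
\end{equation}
Applying \eqref{eq:resolvent} twice gives
\[
 R_n(I-R_m)=4^{-m}AR_nR_m=4^{n-m}(I-R_n)R_m,
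\]
which proves \eqref{eq:hyp}.

Put $\bL=\ell_1(L_1)$, a space isometric to $L_1$. In the rest of the paper, $E\subset\bL$, $J$ and $P$ are those given by Proposition~\ref{prop:projection} for these resolvents.

\section{The geometry of the range}\label{sec:geometry}

The divergence of $(a_j)$ will give a compactness property of $E$. Its slowness will prevent $E$ from embedding in $\ell_1$.

\subsection{Compact layers}

For integers $l\ge0$ define
\[
 \phi_l(t)=\operatorname{sgn}(t)\min\{(|t|-l)_+,\,1\}.
\]
These functions are nondecreasing, $1$-Lipschitz and bounded by one, and they vanish at zero. Their sum is the identity, so monotonicity gives
\begin{equation}\label{eq:layers}
 \sum_{l\ge0}\phi_l(t)=t,\qquad \sum_{l\ge0}|\phi_l(t)-\phi_l(t')|=|t-t'|.
\end{equation}
We call the functions $\phi_l(x_m)\in L_1$ the \emph{layers} of $x=(x_m)\in\bL$.

\begin{lemma}\label{lem:energy}
For $x\in E$ with $\|x\|\le1$ and all $m,l,k\ge0$,
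\begin{equation}\label{eq:energy}
 \|\phi_l(x_m)-\EE_k\phi_l(x_m)\|_1\le\Big(\frac{3\cdot8^m}{a_{k+1}}\Big)^{1/2}.
\end{equation}
In particular, for fixed $m$ and $l$, the set $\{\phi_l(x_m):x\in E,\ \|x\|\le1\}$ is relatively norm compact in $L_1$.
\end{lemma}
\begin{proof}
Let $\tau_j$ change the sign of the $j$th coordinate. For polynomials $u,v$ we have $Au=\frac12\sum_ja_j(u-u\circ\tau_j)$, and hence
\[
 \int vAu\,d\mu=\frac14\sum_ja_j\int(u-u\circ\tau_j)(v-v\circ\tau_j)\,d\mu.
\]
Take $v=\phi_l(u)$, which is again a polynomial. Since $(\phi_l(s)-\phi_l(t))^2\le(s-t)(\phi_l(s)-\phi_l(t))$ and $|v|\le1$,
\[
 \int vAv\,d\mu\le\int vAu\,d\mu\le\|Au\|_1.
\]
If $\alpha\not\subset\{1,\dots,k\}$, then $a(\alpha)\ge a_{k+1}$. Parseval's identity therefore gives
\[
 \|v-\EE_kv\|_1^2\le\|v-\EE_kv\|_2^2\le a_{k+1}^{-1}\|Au\|_1.
\]
Now let $u=2^mD_mf$ with $f$ a polynomial. By \eqref{eq:resolvent}, $\|Au\|_1\le3\cdot8^m\|f\|_1$. Thus
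\[
 \|(I-\EE_k)\phi_l(2^mD_mf)\|_1^2\le3\cdot8^m\|f\|_1/a_{k+1}.
\]
Both sides are continuous in $f\in L_1$, so the inequality holds for every $f\in L_1$. For $x=Jf$ we have $\|f\|_1\le\|x\|$, and \eqref{eq:energy} follows. The last assertion holds because $\EE_k$ has finite rank and $a_k\to\infty$.
\end{proof}

\begin{corollary}\label{cor:Schur}
The space $E$ has the Schur property.
\end{corollary}
\begin{proof}
Let $(x^i)$ be weakly null in the unit ball of $E$. By the Dunford--Pettis theorem, both $\sum_{m>M}\|x^i_m\|_1$ and, for fixed $m$,
\[
 \Big\|x_m^i-\sum_{l<M}\phi_l(x_m^i)\Big\|_1=\int(|x_m^i|-M)_+\,d\mu
\]
tend to zero as $M\to\infty$, uniformly in $i$. By Lemma~\ref{lem:energy} the sequence is totally bounded, and so it is norm null.
\end{proof}

\subsection{Large weak neighbourhoods}

\begin{proposition}\label{prop:notAUC}
There is a nonempty bounded set $\mathcal C\subset E$ in which every point $x$ is the weak limit of a net $(x_\beta)\subset\mathcal C$ with $\|x_\beta-x\|\ge1/2$. Consequently $E$ fails the Radon--Nikod\'ym property, has no equivalent AUC norm, and does not embed isomorphically into $\ell_1$.
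\end{proposition}
\begin{proof}
Let $\mathcal D$ be the set of nonnegative polynomials with integral one, and put $\mathcal C=JR_0(\mathcal D)$. The operator $JR_0$ is bounded, hence weakly continuous, and $\|JR_0g\|\ge\|R_0g\|_1$. It suffices to find, in each weak neighbourhood $O\subset L_1$ of a given $f\in\mathcal D$, an $f'\in\mathcal D$ with $\|R_0f'-R_0f\|_1\ge1/2$.

Take $n$ so large that $f$ does not depend on the coordinates in $I_n$. For $\xi\in G$ put
\[
 d_{n,\xi}=\prod_{j\in I_n}(1+\xi_jr_j).
\]
Then $fd_{n,\xi}\in\mathcal D$. For $h\in L_\infty$ and $\mathcal G_n=\sigma(r_j:j\in I_n)$,
\[
 \int hfd_{n,\xi}\,d\mu-\int hf\,d\mu=\EE(hf\mid\mathcal G_n)(\xi)-\int hf\,d\mu.
\]
As functions of $\xi$, the right-hand sides are the projections of $hf$ onto mutually orthogonal subspaces of $L_2$. They tend to zero in $L_2$ by Bessel's inequality. Apply this to the finitely many functionals defining a basic neighbourhood inside $O$. For every large $n$ we obtain a $\xi$ with $f'=fd_{n,\xi}\in O$.

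To separate $R_0f'$ from $R_0f$, let
\[
 W=\Big\{\Big|\frac1{N_n}\sum_{j\in I_n}\xi_jr_j\Big|\le N_n^{-1/4}\Big\}.
\]
Chebyshev's inequality gives $\mu(W)\ge1-N_n^{-1/2}$. Under the density
\[
 T_td_{n,\xi}=\prod_{j\in I_n}(1+e^{-tn}\xi_jr_j),
\]
the variables $\xi_jr_j$, $j\in I_n$, are independent with mean $e^{-tn}$ and variance at most one. By \eqref{eq:blocks}, $e^{-tn}\ge2N_n^{-1/4}$ whenever $t\le s_n:=(n^2-1)\log2/n$. For these $t$, Chebyshev's inequality gives $\int_WT_td_{n,\xi}\,d\mu\le N_n^{-1/2}$.

We have $T_tf'=T_tf\cdot T_td_{n,\xi}$. The function $T_tf$ has integral one and is independent of $\mathcal G_n$. Integrating against $e^{-t}\,dt$ gives
\[
 \int_WR_0f'\,d\mu\le N_n^{-1/2}+e^{-s_n},\qquad \int_WR_0f\,d\mu=\mu(W)\ge1-N_n^{-1/2}.
\]
The difference exceeds $1/2$ for large $n$, which proves the first assertion.

Every nonempty relatively weakly open subset of $\overline{\mathcal C}$ meets $\mathcal C$, and so has diameter at least $1/2$. Thus $\overline{\mathcal C}$ has no small slices, and the Radon--Nikod\'ym property fails.

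Suppose that $|\cdot|$ is an equivalent AUC norm on $E$, with modulus $\overline\delta$. Choose $c>0$ such that the nets above satisfy $|x_\beta-x|\ge2c$, and let $r=\sup_{x\in\mathcal C}|x|>0$. The distance from the weakly null net $x_\beta-x$ to any closed finite-codimensional subspace tends to zero. Therefore, for nonzero $x\in\mathcal C$,
\[
 r\ge\limsup_\beta|x_\beta|\ge|x|\bigl(1+\overline\delta(c/r)\bigr).
\]
Letting $|x|\to r$ gives a contradiction. Since subspaces of $\ell_1$ are AUC, $E$ does not embed into $\ell_1$.
\end{proof}

\section{Nonlinear liftings and the linear obstruction}\label{sec:main}

\subsection{Lifting the layers to \texorpdfstring{$\ell_1$}{l1}}

Each $L_1(\cF_k)$ is isometric to $\ell_1^{2^k}$. Hence
\[
 Y=\Big(\bigoplus_{m,k\ge0}L_1(\cF_k)\Big)_{\ell_1}
\]
is isometric to $\ell_1$. Define
\[
 \Sigma:Y\to\bL,\quad(\Sigma y)_m=\sum_ky_{m,k},\qquad q=P\Sigma:Y\to E,\qquad H=\ker q.
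\]
Then $\|\Sigma\|\le1$ and $\|q\|\le21$.

\begin{proposition}\label{prop:lift}
The operator $q$ has approximate liftings with constant $3$.
\end{proposition}
\begin{proof}
Fix $\delta>0$. By Lemma~\ref{lem:energy}, choose integers $k(m,l)$, strictly increasing in $l$ for each $m$, such that
\[
 \|\phi_l(x_m)-\EE_{k(m,l)}\phi_l(x_m)\|_1\le\frac\delta{21}\,2^{-m-l-2}\qquad(x\in E,\ \|x\|\le1).
\]
For $x\in E$, let $\sigma_0(x)\in Y$ have the entry $\EE_{k(m,l)}\phi_l(x_m)$ in position $(m,k(m,l))$ for all $m,l$, and zero elsewhere. Then $\sigma_0(0)=0$. Conditional expectations are contractions, so \eqref{eq:layers} gives
\[
 \|\sigma_0(x)-\sigma_0(x')\|\le\sum_{m,l}\|\phi_l(x_m)-\phi_l(x'_m)\|_1=\|x-x'\|.
\]
For $\|x\|\le1$, the first identity in \eqref{eq:layers} gives $\|\Sigma\sigma_0(x)-x\|\le\delta/21$. Since $Px=x$, we obtain $\|q\sigma_0(x)-x\|\le\delta$.

Put $\sigma(0)=0$ and $\sigma(x)=\|x\|\sigma_0(x/\|x\|)$ for $x\ne0$. This map satisfies \eqref{eq:approx}. For $0<\|x\|\le\|x'\|$,
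\[
 \|\sigma(x)-\sigma(x')\|\le\|x\|\,\Big\|\frac x{\|x\|}-\frac{x'}{\|x'\|}\Big\|+\|x'\|-\|x\|\le3\|x-x'\|.
\]
Also $\|\sigma(x)\|\le\|x\|$, so $\sigma$ is $3$-Lipschitz.
\end{proof}

Apply Proposition~\ref{prop:section} to $q$ and to the $\ell_1$-sum of countably many copies of $q$. Both $Y$ and $\ell_1(Y)$ are isometric to $\ell_1$, so
\begin{equation}\label{eq:split}
 \ell_1\approx H\oplus E,\qquad \ell_1\approx\ell_1(H)\oplus\ell_1(E).
\end{equation}

\subsection{The obstruction in quotient renormings}

For $0<\eps\le1$, let $Y_\eps$ be $Y$ with the graph norm
\begin{equation}\label{eq:Yeps}
 |y|_\eps=\max\{\eps\|y\|,\|qy\|\},\qquad \eps\|y\|\le|y|_\eps\le21\|y\|.
\end{equation}
For $x\in E$, let $\iota_kx\in Y$ have the entry $\EE_kx_m$ in position $(m,k)$ for every $m$, and zero elsewhere. The maps $\iota_k$ are linear contractions. Martingale convergence and dominated convergence give $q\iota_kx\to x$ in norm. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and define a linear contraction
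\begin{equation}\label{eq:g}
 g:E\to Y^{**},\qquad gx=w^*\text{-}\lim_{k\to\mathcal U}\iota_kx.
\end{equation}
Then $q^{**}gx=x$ for all $x\in E$.

\begin{lemma}\label{lem:obstruction}
Every projection $\rho$ of $Y_\eps^{**}$ onto $Y_\eps$ has norm at least $1/(2\eps)$. The space $H$ is not complemented in $H^{**}$.
\end{lemma}
\begin{proof}
The spaces $Y^{**}$ and $Y_\eps^{**}$ have the same elements and the same weak-star topology. Lower semicontinuity of the bidual norm gives
\[
 |gx-\iota_kx|_\eps\le\limsup_j|\iota_jx-\iota_kx|_\eps\le\max\{2\eps\|x\|,\ \|x-q\iota_kx\|\}.
\]
The projection $\rho$ fixes $\iota_kx$, and $q$ is a contraction on $Y_\eps$. Hence
\[
 \|q\rho gx-q\iota_kx\|\le\|\rho\|\max\{2\eps\|x\|,\ \|x-q\iota_kx\|\}.
\]
Letting $k\to\infty$ gives $\|q\rho g-I_E\|\le2\eps\|\rho\|$. If this bound were less than one, $q\rho g$ would be invertible and $\rho g$ would embed $E$ into $\ell_1$. Proposition~\ref{prop:notAUC} excludes that.

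Since $q$ is onto, $H^{**}$ is canonically $\ker q^{**}$. Suppose that $\pi:H^{**}\to H$ is a bounded projection. For $x\in E$ choose $y$ with $qy=x$, and put
\[
 Tx=y+\pi(gx-y).
\]
This does not depend on the choice of $y$, so $T$ is linear. It is bounded by the open mapping theorem, and $qT=I_E$. Again $E$ would embed into $\ell_1$.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:A}
The spaces $E$ and $H$ have all the properties stated in Theorem A.
\end{theorem}
\begin{proof}
The space $E$ is complemented in $\bL$, which is isometric to $L_1$. Property (i) is Corollary~\ref{cor:Schur} together with Proposition~\ref{prop:notAUC}, and (ii) is Lemma~\ref{lem:obstruction}. Since $E$ does not embed into $\ell_1$, it is isomorphic to neither $H$ nor $\ell_1$. Since $\ell_1$ is complemented in its bidual, $H\not\cong\ell_1$.

Both $E$ and $H$ are non-reflexive, by (i) and (ii). The Kadec--Pe\l czy\'nski theorem gives $E\cong\ell_1\oplus E$ and $H\cong\ell_1\oplus H$. Put $V=\ell_1(H)\oplus\ell_1(E)$. Then $V\cong V\oplus E$, and Pe\l czy\'nski's decomposition method with \eqref{eq:split} gives
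\[
 \ell_1\approx V\cong V\oplus E\approx\ell_1\oplus E\cong E.
\]
The same chain with $H$ in place of $E$ gives $\ell_1\approx H$.
\end{proof}

\begin{theorem}\label{thm:B}
The spaces $Y_\eps$ in \eqref{eq:Yeps} satisfy Theorem B. The space $Z=(\bigoplus_{n\ge1}Y_{2^{-n}})_{\ell_1}$ is almost Lipschitz equivalent to $\ell_1$ and is not complemented in its bidual.
\end{theorem}
\begin{proof}
The operator $q:Y_\eps\to E$ is a contraction, and its kernel $(H,\eps\|\cdot\|)$ is isometric to $H$. By Proposition~\ref{prop:lift} and \eqref{eq:Yeps}, it has approximate liftings with constant $63$. Proposition~\ref{prop:section} gives $Y_\eps\approx H\oplus E$ with a constant independent of $\eps$. Together with \eqref{eq:split}, this proves (i).

Assertion (ii) is Lemma~\ref{lem:obstruction}. An isomorphism between $Y_\eps$ and $\ell_1$ of distortion $d$ yields a projection $Y_\eps^{**}\to Y_\eps$ of norm at most $d$. This gives the lower bound in (iii). The upper bound is \eqref{eq:Yeps}.

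The sum of the maps $q:Y_{2^{-n}}\to E$ is a contraction $Z\to\ell_1(E)$. It has approximate liftings with constant $63$, and its kernel is isometric to $\ell_1(H)$. Thus $Z\approx\ell_1(H)\oplus\ell_1(E)\approx\ell_1$. If $Z$ were $\lambda$-complemented in its bidual, so would be each summand $Y_{2^{-n}}$. This contradicts (ii) for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Since $X$ contains a complemented copy of $\ell_1$, we have $X\cong X\oplus\ell_1\approx X\oplus Z$. The last space is not complemented in its bidual, because its summand $Z$ is not. It is therefore not isomorphic to $X$.

Every infinite-dimensional $L_1(\mu)$ is complemented in its bidual and contains a complemented $\ell_1$ spanned by disjoint functions. The trace class is a dual space, and its diagonal is a complemented copy of $\ell_1$.
\end{proof}

\section{Further questions}\label{sec:questions}

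Differentiation separates $E$ from $\ell_1$ in the Lipschitz category. The same argument does not separate $H$ from $\ell_1$, since each of these spaces embeds linearly into the other.

\begin{problem}
Is $H$ Lipschitz equivalent to $\ell_1$? Is $L_1\oplus H$ Lipschitz equivalent to $L_1$?
\end{problem}

Our results exhibit three isomorphism types in the uniform class of $\ell_1$, but they do not describe that class.

\begin{problem}
Which Banach spaces are uniformly homeomorphic to $\ell_1$? Are there continuum many isomorphism types among them?
\end{problem}

The counterexample for asymptotic convexity is non-reflexive, and the proof relies on the exact additivity in \eqref{eq:layers}.

\begin{problem}
If $X$ is uniformly homeomorphic to a reflexive AUC space, must $X$ have an equivalent AUC norm?
\end{problem}

\section{Conclusion}

An $O(\eps)$ approximation of the identity in graph norms produces a complemented subspace of $L_1$. For resolvents whose rates diverge slowly, each layer of the unit ball of this subspace is relatively compact, although the subspace fails the Radon--Nikod\'ym property. The layers lift to $\ell_1$ with arbitrarily small error and a fixed Lipschitz constant, which is enough for a uniformly continuous section. No linear section exists, and the graph norms of the quotient map measure this failure at the exact order $1/\eps$. As a result, $\ell_1$ and $L_1$ are not determined by their uniform structure, and uniform homeomorphisms do not preserve the existence of an equivalent AUC norm.

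\end{document}
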